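\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Ic}{\mathcal I}
\newcommand{\mm}{\mathfrak m}
\newcommand{\nn}{\mathfrak n}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\ab}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\eb}{\mathbf e}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\height}{height}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
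\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Claim}[Theorem]{Claim}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Problem}[Theorem]{Problem}
\newtheorem{Question}[Theorem]{Question}

\title{Bourbaki ideals and the lifting problem in codimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use graded Bourbaki sequences to study the lifting of hypersurfaces from the general hyperplane section of a variety of codimension two. We show that Mezzetti's conjecture on this problem is false in every large dimension $r$, even for normal varieties, and that the coefficient $r-1$ in the conjectured bound cannot be replaced by any positive power of $r$. The examples are Bourbaki ideals of Koszul cycles on Segre products. In the second part we obtain by the same method factorial graded rings, satisfying any prescribed Serre condition, whose equations have degree exponential in a power of the multiplicity.
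\end{abstract}

\maketitle

\section{Introduction}

In this paper we apply Bourbaki sequences to varieties of small codimension. Let $S$ be a standard graded polynomial ring over an algebraically closed field $K$, and $M$ a finitely generated graded torsionfree $S$-module. A {\it graded Bourbaki sequence} of $M$ is an exact sequence
\[
0\to F\to M\to I(m)\to 0,
\]
in which $F$ is graded free and $I$ is a graded ideal of height at least two. The construction goes back to Bourbaki \cite[Chapter VII, \S 4]{B}. Herzog, Kumashiro and Stamate \cite{HKS} recognize such sequences by the height of an ideal of minors, and obtain them from general elements of $M$. They show that the {\it Bourbaki number} $m$ is determined by the degrees of these elements and by numerical invariants of $M$, and they work out the case of the Koszul cycles of the residue field. We exploit the following consequence. The degree of $S/I$ depends only on coarse numerical data of $M$, whereas $I$ inherits the generators and the low local cohomology of $M$, however complicated these are.

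Let $X\subset\PP^{r+2}$ be an integral variety of dimension $r$, and $H$ a general hyperplane. Let $s$ be the least degree of a hypersurface of $H$ containing $X\cap H$. We say that $X$ has {\it non-lifting degree} $s$ if $X$ itself lies on no hypersurface of degree $s$. Mezzetti \cite{Me} conjectured that the following problem has a positive answer.

\begin{Problem}\label{problem}
Let $K$ have characteristic zero, and let $X\subset\PP^{r+2}$ be an integral variety of dimension $r$ with non-lifting degree $s$. Is it true that
\begin{equation}\label{conj}
\deg X\le s^2-(r-1)s+\binom r2+1\,?
\end{equation}
\end{Problem}

For curves this is Laudal's generalized trisecant lemma \cite{La}, in the form given by Gruson and Peskine \cite{GP}. The case of surfaces is treated in \cite{MR} and that of threefolds in \cite{Me}. For further cases, and for results under additional hypotheses, see \cite{Ro,Va}. Equality in \eqref{conj} is attained by Bourbaki ideals of the second Koszul cycle of $K$, which are among the arithmetically Buchsbaum varieties of Chang \cite{Ch}. We know of no earlier counterexample.

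The paper is arranged as follows. Section \ref{sec2} collects some facts about modules on Segre products. In Section \ref{sec3} we express the coefficient of $s$ in the degree of a non-lifting Bourbaki variety in terms of the Bourbaki number. In Section \ref{sec4} we construct modules which behave like the second Koszul cycle but have much smaller Bourbaki numbers. This settles Problem \ref{problem}.

\begin{Theorem}[cf. Theorem \ref{lifting} and Corollary \ref{false}]
Let $K$ have characteristic zero.
\begin{enumerate}[{\rm (a)}]
\item For every $r\ge 250000$ there are normal varieties violating \eqref{conj}.
\item Let $\varepsilon>0$, and let $r$ be large enough in terms of $\varepsilon$. Then for all $s\gg0$ there is a normal variety $X\subset\PP^{r+2}$ of dimension $r$ and non-lifting degree $s$ such that $\deg X>s^2-r^{\varepsilon}s$.
\end{enumerate}
\end{Theorem}

Section \ref{sec5} contains a second application. Eisenbud and Goto \cite{EG} predicted that a nondegenerate graded prime ideal $I$ satisfies $\reg I\le\deg S/I-\height I+1$. McCullough and Peeva \cite{MP} showed that there is no polynomial bound in terms of the degree, and Choe \cite{Cho} gave counterexamples of fixed dimension and codimension. The Rees-like algebras used in \cite{MP} are not normal \cite{MMM}, and it has been asked which conditions on the singularities restore a bound, see \cite{MMM,MPS}. We show that factoriality together with a fixed Serre condition does not give a polynomial bound, even for the degrees of the equations.

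\begin{Theorem}[cf. Theorem \ref{factorial}]
For every $k$ there are a constant $\eta>0$ and nondegenerate graded prime ideals $I\subset S$ of height three, with $\deg S/I$ arbitrarily large, such that $S/I$ is factorial and satisfies $(S_k)$, and $I$ has a minimal generator of degree at least $2^{(\deg S/I)^{\eta}}$.
\end{Theorem}

Several ingredients come from earlier work. Bourbaki sequences were used to construct prime ideals and normal domains in \cite{EvG,Mi}, and with indeterminate coefficients in \cite{SUV}. Pushing forward line bundles from products of projective spaces is a technique of Eisenbud and Schreyer \cite{ES}. Producing a socle element from a form whose coefficients are distinct variables is an idea of McCullough \cite{Mc}. Ullery \cite{U} encoded a large matrix in one graded component of a module of rank one.

We end with some conventions. The field $K$ is always algebraically closed, $\mm$ is the graded maximal ideal of $S$, and $(-)^*$ is the dual into the base ring. For a graded torsionfree module $M$ of rank $\rho$ we define $c_1(M)$ by $(\bigwedge^\rho M)^{**}\cong S(c_1(M))$. This is the first Chern class of the sheaf associated with $M$.

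\section{Preliminaries}\label{sec2}

Let $Y$ be a product of projective spaces, with $\dim Y=p$. Let $\Oc_Y(1)=\Oc_Y(1,\dots,1)$, and let $\nu$ be its degree. For a line bundle $\Lc$ on $Y$ we set
\[
D(\Lc)=\bigoplus_{t\in\ZZ}H^0(Y,\Lc(t)).
\]
Then $R=D(\Oc_Y)$ is the {\it Segre ring} of $Y$. We fix a Noether normalization $A\subset R$ generated by $p+1$ linear forms, and write $\nn$ for its graded maximal ideal.

\begin{Lemma}\label{segre}
\begin{enumerate}[{\rm (a)}]
\item $D(\Lc)$ is a finitely generated reflexive $A$-module of rank $\nu$, which is free at all primes other than $\nn$. For $i\ge1$ we have $H^{i+1}_\nn(D(\Lc))\cong\bigoplus_tH^i(Y,\Lc(t))$.
\item Suppose that all components of the multidegree of $\Lc$ have absolute value at most $\theta$. Then $D(\Lc)$ embeds into $A(\theta)^\nu$. Moreover, there are $(p+1)\nu$ homogeneous elements of degree at most $\theta+p$ which generate $D(\Lc)$ at all primes other than $\nn$.
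\end{enumerate}
\end{Lemma}

\begin{proof}
The inclusion $A\subset R$ defines a finite flat map $\pi\colon Y\to\PP^p$ of degree $\nu$, and $D(\Lc)$ is the module of twisted sections of the vector bundle $\pi_*\Lc$. This gives (a).

By the K\"unneth formula, $\Oc_Y(t)$ has no intermediate cohomology, and no top cohomology when $t\ge0$. Hence $R$ is a free $A$-module with a basis in degrees between $0$ and $p$. A nonzero section of $\Lc^{-1}(\theta)$ embeds $D(\Lc)$ into $R(\theta)$, which in turn embeds into $A(\theta)^\nu$. Finally, $p+1$ general sections of $\Lc(\theta)$ have no common zero. Their products with the basis of $R$ are the required elements.
\end{proof}

\begin{Lemma}\label{chern}
Let $M$ be a graded torsionfree $S$-module of rank $\rho$. If $M$ embeds into a direct sum of copies of $S(\theta)$, then $c_1(M)\le\rho\theta$. If $M$ contains $\rho$ linearly independent homogeneous elements of degree at most $\delta$, then $c_1(M)\ge-\rho\delta$.
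\end{Lemma}

\begin{proof}
In the first case a suitable projection gives a nonzero map $S(c_1(M))\to S(\rho\theta)$. In the second case the wedge product of the elements is a nonzero element of $S(c_1(M))$ of degree at most $\rho\delta$.
\end{proof}

We will also use the depth lemma \cite[Proposition 1.2.9]{BH} without further mention.

\section{The Bourbaki number and the lifting problem}\label{sec3}

In this section and the next, $K$ has characteristic zero and $S=K[t_0,\dots,t_n]$ with $n=r+2\ge3$.

\begin{Theorem}\label{bourbaki}
Let $M$ be a finitely generated graded reflexive $S$-module of rank $\rho\ge2$, with associated sheaf $\Mc$ on $\PP^n$, and let $\delta$ be an integer. Assume the following conditions.
\begin{enumerate}[{\rm (i)}]
\item $M_j=0$ for $j\le1$, and $H^2_\mm(M)\cong K$, in degree $0$.
\item There is a closed set $\Sigma\subset\PP^n$ of codimension at least four, such that $\Mc(\delta)$ is locally free and generated by global sections outside $\Sigma$, and $\depth\Mc_x\ge3$ for all $x\in\Sigma$.
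\end{enumerate}
Set $\alpha=c_1(M)+(\rho-2)\delta+2$. Then there is an integer $\beta$ such that for all $s\gg0$ there is a normal variety $X\subset\PP^n$ of codimension two with non-lifting degree $s$ and
\[
\deg X=s^2-\alpha s+\beta.
\]
\end{Theorem}

\begin{proof}
Let $s\ge2$ be so large that $k=s-\alpha+1\ge\delta$. Set
\[
\Fc=\Oc(-\delta)^{\rho-2}\oplus\Oc(-k),
\]
and let $\varphi\colon\Fc\to\Mc$ be a general map. The bundle $\Fc^*\otimes\Mc$ is generated by global sections on $U=\PP^n\setminus\Sigma$. We apply Bertini's theorem for degeneracy loci, which follows from generic smoothness (see \cite{Kl}). The locus in $U$ where $\rank\varphi\le\rho-2$ is empty or of pure codimension two. It is nonsingular outside the locus where $\rank\varphi\le\rho-3$, and the latter has codimension at least six.

In particular $\varphi$ is injective. By the Hilbert--Burch theorem, $\Coker\varphi$ is, on $U$, a twist of the ideal sheaf of the first locus, and this locus is Cohen--Macaulay. At a point $x\in\Sigma$ we have $\dim\Oc_x\ge4$, so $\depth(\Coker\varphi)_x\ge3$. Therefore $\Coker\varphi$ is torsionfree of rank one, and we obtain a Bourbaki sequence
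\begin{equation}\label{seq}
0\to\Fc\to\Mc\to\Ic_X(m)\to0
\end{equation}
with $X$ of codimension at least two. Comparing first Chern classes, we find the Bourbaki number
\[
m=c_1(M)+(\rho-2)\delta+k=s-1.
\]

For $x\in X\cap\Sigma$ we have $\depth\Oc_{X,x}\ge2$. Hence no component of $X$ is contained in $\Sigma$, and $X$ has pure codimension two and satisfies $(S_2)$. Its singular locus has codimension at least four in $\PP^n$, so $X$ is normal.

Since $n\ge3$, the sheaf $\Fc$ and its twists have no $H^1$ and no $H^2$. Thus \eqref{seq} and (i) give
\begin{equation}\label{coh}
H^0(\Ic_X(j))=0\ \text{ for } j\le s,\qquad
H^1(\Ic_X(j))\cong\begin{cases}K&\text{if }j=s-1,\\0&\text{otherwise.}\end{cases}
\end{equation}
It follows that $X$ is nonempty. It is connected because $H^1(\Ic_X)=0$, and so it is integral. No hyperplane $H$ contains $X$, whence we have exact sequences
\[
0\to\Ic_X(j-1)\to\Ic_X(j)\to\Ic_{X\cap H,H}(j)\to0.
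\]
By \eqref{coh}, the last sheaf has no sections for $j<s$, and has a nonzero section for $j=s$. Therefore $X$ has non-lifting degree $s$.

It remains to compute the degree. With $h$ the hyperplane class, write
\[
c(\Mc)(1-\delta h)^{-(\rho-2)}=1+(\alpha-2)h+\gamma h^2+\cdots.
\]
The integer $\gamma$ does not depend on $s$. Dividing by $1-kh$ and using \eqref{seq}, we get
\[
\deg X=c_2(\Ic_X(m))=k(k+\alpha-2)+\gamma=(s-\alpha+1)(s-1)+\gamma.
\]
This is the desired formula, with $\beta=\alpha-1+\gamma$.
\end{proof}

\begin{Example}\label{chang}
Let $M$ be the second Koszul cycle of $K$, that is, the module of syzygies of $t_0,\dots,t_n$. Then $\Mc=\Omega_{\PP^n}$, $\rho=n$ and $c_1(M)=-n-1$. The theorem applies with $\delta=2$ and $\Sigma=\emptyset$, and it gives $\alpha=r-1$ and $\beta=\binom r2+1$. These are the coefficients in \eqref{conj}.
\end{Example}

To answer Problem \ref{problem} it is thus enough to find a module as in Theorem \ref{bourbaki} with $\alpha<r-1$.

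\section{Bourbaki ideals of Koszul cycles on a Segre product}\label{sec4}

The module in Example \ref{chang} is the kernel of the map $S(-1)^{n+1}\to S$, in which each variable requires its own summand. We will replace the source by a module of bounded rank having many generators. Throughout this section we fix $c\ge2$, assume $n\ge c+2$, and set
\[
e=\lfloor(n+1)^{1/c}\rfloor,\qquad\eb=(e,\dots,e)\in\ZZ^c.
\]

\subsection{Construction of the module}

We apply Section \ref{sec2} to $Y=(\PP^1)^c\times\PP^2$, for which $p=c+2$ and $\nu=(c+2)!/2$. Let $x_i,y_i$ be the coordinates on the $i$th line. For $\ab\in\ZZ^c$, let $V(\ab)$ be the space of forms of multidegree $\ab$ in these variables.

We regard $S$ as a free $A$-module by sending the $c+3$ variables of $A$ to $t_0^2,\dots,t_{c+2}^2$. Set $\qq=(t_0,\dots,t_{c+2})$ and
\[
L(\ab)=D(\Oc_Y(\ab,0))\otimes_AS,
\]
graded so that $H^0(Y,\Oc_Y(\ab,0)(t))$ has degree $2t$. This is a reflexive $S$-module of rank $\nu$, free at the primes which do not contain $\qq$.

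Suppose that $\ab$ has nonnegative entries. Because of the factor $\PP^2$, the bundle $\Oc_Y(\ab,0)(t)$ has no sections for $t<0$. Hence
\begin{equation}\label{low}
L(\ab)_j=0\ \text{ for }j<0,\qquad L(\ab)_0=V(\ab),\qquad L(\ab)_1=V(\ab)\otimes_KS_1.
\end{equation}
By the K\"unneth formula $H^1(Y,\Oc_Y(\ab,0)(t))=0$ for all $t$. So Lemma \ref{segre} and flatness give
\begin{equation}\label{depth3}
\depth L(\ab)_\pp\ge3\quad\text{for all primes }\pp\supseteq\qq.
\end{equation}

We now define two lists of forms. Let $\sigma=\prod_{i=1}^c(x_iy_i)^e\in V(2\eb)$. The first list consists of the $2c$ monomials
\[
g_i=x_i^{e+1}\prod_{j<i}(x_jy_j)^e,\qquad g_i'=y_i^{e+1}\prod_{j<i}(x_jy_j)^e\qquad(1\le i\le c).
\]

Since $n+1<(e+1)^c$, we may write $n+1=\sum_{i=0}^{c-1}n_i(e+1)^i$ with $0\le n_i\le e$. For each $i$ with $n_i\ne0$ let
\[
\bb_i=(\underbrace{e,\dots,e}_{i},\,n_i-1,\,0,\dots,0)\in\ZZ^c.
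\]
Then $\dim V(\bb_i)=n_i(e+1)^i$, and every monomial in $V(\bb_i)$ divides $\sigma$. There are exactly $n+1$ pairs $(i,\mu)$ with $\mu$ a monomial in $V(\bb_i)$. We label the variables of $S$ bijectively by these pairs, writing them as $t_{i,\mu}$. The second list consists of the forms
\[
f_i=\sum_{\mu}t_{i,\mu}\frac{\sigma}{\mu}\in V(2\eb-\bb_i)\otimes_KS_1\qquad(n_i\ne0).
\]

Denote the members of both lists together by $h_1,\dots,h_q$, so that $2c<q\le3c$. We have $h_j\in V(2\eb-\ab_j)\otimes_KS_{\epsilon_j}$, where $\epsilon_j\in\{0,1\}$ and the entries of $\ab_j$ lie between $0$ and $2e$. Multiplication by these forms defines a graded map
\[
\Phi\colon\bigoplus_{j=1}^qL(\ab_j)(-\epsilon_j)\longrightarrow L(2\eb).
\]
We let $M=\Ker\Phi$ be the module of first Koszul cycles.

\begin{Lemma}\label{tiling}
We have $\Coker\Phi\cong K$, in degree $0$, and $M_j=0$ for $j\le1$.
\end{Lemma}

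\begin{proof}
Consider first the map of $A$-modules with target $D(\Oc_Y(2\eb,0))$ which is given by the $g_i$ and $g_i'$ alone. Let $w\ne\sigma$ be a monomial of multidegree $2\eb$, and let $i$ be the first index for which the part of $w$ in $x_i,y_i$ is not $(x_iy_i)^e$. Then $w$ is divisible by exactly one of $g_i,g_i'$, and by no other member of the first list. No member of that list divides $\sigma$. Thus in degree $0$ our map is injective, with cokernel spanned by $\sigma$. In positive degrees it is surjective, because a monomial of degree greater than $2e$ in $x_1,y_1$ is divisible by $g_1$ or $g_1'$.

It follows that $\Phi$ is injective in degree $0$, and that $\Coker\Phi$ is generated by the class of $\sigma$, which is nonzero. For a monomial $\mu'\in V(\bb_i)$ we have
\[
f_i\mu'=t_{i,\mu'}\sigma+\sum_{\mu\ne\mu'}t_{i,\mu}\frac{\sigma\mu'}{\mu}.
\]
The monomials $\sigma\mu'/\mu$ in the sum are different from $\sigma$, so they belong to the image of $\Phi$. Hence every variable of $S$ annihilates the class of $\sigma$, and $\Coker\Phi\cong K$.

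In particular $\Phi$ is surjective in degree $1$. By \eqref{low}, in this degree the target has dimension $(n+1)\dim V(2\eb)$, and the source has dimension
\[
(n+1)(\dim V(2\eb)-1)+\sum_i\dim V(\bb_i).
\]
These numbers are equal, so $M_1=0$. By \eqref{low} there is nothing in negative degrees.
\end{proof}

\begin{Proposition}\label{module}
The module $M$ satisfies the assumptions of Theorem \ref{bourbaki} with $\delta=4e+2c+6$. Its rank $\rho$ is at most $(3c-1)\nu$, and $c_1(M)\le4e\rho$.
\end{Proposition}

\begin{proof}
As the kernel of a map of reflexive modules, $M$ is reflexive. Its rank is $\rho=(q-1)\nu\ge2$. By \eqref{depth3} the source and the target of $\Phi$ have depth at least three. Hence $H^2_\mm(M)\cong H^0_\mm(\Coker\Phi)$, and condition (i) follows from Lemma \ref{tiling}.

Let $\Sigma=V(\qq)$, which has codimension $c+3$. Since $\Phi$ is surjective as a map of sheaves, $\Mc$ is locally free outside $\Sigma$. By \eqref{depth3} it has depth at least three at the points of $\Sigma$.

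Next we find generators. For $i<j$ the Koszul relation between $h_i$ and $h_j$ defines a map
\begin{equation}\label{koszul}
L(\ab_i+\ab_j-2\eb)(-\epsilon_i-\epsilon_j)\longrightarrow M.
\end{equation}
Let $\pp\not\supseteq\qq$ be a prime. The modules $L(\ab)_\pp$ are invertible over $(R\otimes_AS)_\pp$, and multiplication identifies the tensor product of $L(\ab)_\pp$ and $L(\bb)_\pp$ over this ring with $L(\ab+\bb)_\pp$. The kernel of a surjection from a direct sum of invertible modules onto an invertible module is generated by the Koszul relations. So the images of the maps \eqref{koszul} generate $M_\pp$.

The entries of $\ab_i+\ab_j-2\eb$ have absolute value at most $2e$. By Lemma \ref{segre}(b), the source of \eqref{koszul} is generated at $\pp$ by homogeneous elements of degree at most $2(2e+c+2)+2=\delta$. This proves condition (ii).

Finally, Lemma \ref{segre}(b) embeds each $L(\ab_j)$ into $S(4e)^\nu$. Lemma \ref{chern} now gives $c_1(M)\le4e\rho$.
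\end{proof}

\subsection{Counterexamples to Mezzetti's conjecture}

\begin{Theorem}\label{lifting}
Let $r\ge c\ge2$. There are integers $\alpha$ and $\beta$ with
\[
\alpha\le\frac{(3c-1)(c+2)!}{2}\left(8(r+3)^{1/c}+2c+6\right),
\]
such that for all $s\gg0$ there is a normal variety $X\subset\PP^{r+2}$ of dimension $r$ with non-lifting degree $s$ and $\deg X=s^2-\alpha s+\beta$.
\end{Theorem}

\begin{proof}
We apply Theorem \ref{bourbaki} to the module of Proposition \ref{module}. Then
\[
\alpha=c_1(M)+(\rho-2)\delta+2\le\rho(4e+\delta)=\rho(8e+2c+6),
\]
and $e\le(r+3)^{1/c}$.
\end{proof}

\begin{Corollary}\label{false}
\begin{enumerate}[{\rm (a)}]
\item For every $r\ge250000$ and all $s\gg0$, the inequality \eqref{conj} fails for some normal variety.
\item For every $\varepsilon>0$, all $r\gg0$ and all $s\gg0$, there is a normal variety $X\subset\PP^{r+2}$ of dimension $r$ with non-lifting degree $s$ and $\deg X>s^2-r^\varepsilon s$.
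\end{enumerate}
\end{Corollary}

\begin{proof}
(a) For $c=2$ we get $\alpha\le480\sqrt{r+3}+600$. This is less than $r-1$ when $r\ge250000$.

(b) Fix $c\ge2$ with $c>1/\varepsilon$. Then $\alpha<r^\varepsilon$ for $r\gg0$.
\end{proof}

We have not tried to optimize the constant in (a). Our argument also leaves the following open.

\begin{Question}
What is the least $r$ for which \eqref{conj} fails? Does \eqref{conj} hold for all locally Cohen--Macaulay varieties?
\end{Question}

\section{Factorial rings with equations of large degree}\label{sec5}

In this section the characteristic of $K$ is arbitrary, and we fix an integer $k\ge2$.

\subsection{An alternating version of Bourbaki sequences}

To obtain factorial rings we replace the general elements of $M$ by a generic element of $\bigwedge^2M$. For vector bundles, the resulting Pfaffian complexes are studied in \cite{W}.

We need two facts about a generic alternating matrix of odd size at least five, over any field. The ideal of its submaximal Pfaffians has height three and is resolved by the complex of Buchsbaum and Eisenbud \cite{BE}. The quotient by this ideal is a factorial domain \cite{Av,KL}.

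\begin{Proposition}\label{pfaffian}
Let $M$ be a finitely generated graded reflexive $S$-module of rank $2h+1\ge5$. Let $U\subseteq\Spec S$ be an open set whose complement has codimension at least $k+3$, and let $m_1,\dots,m_\mu\in M_\delta$. Assume that
\begin{enumerate}[{\rm (i)}]
\item for $\pp\in U$, the module $M_\pp$ is free and generated by $m_1,\dots,m_\mu$;
\item for $\pp\notin U$, the modules $M_\pp$ and $M^*_\pp$ have depth at least $k+2$.
\end{enumerate}
Let $T=S[z_{ij}\mid1\le i<j\le\mu]$ be standard graded, and set $m=h(2\delta+1)+c_1(M)$. Then there is a nondegenerate graded prime ideal $I\subset T$ of height three with the following properties.
\begin{enumerate}[{\rm (a)}]
\item $T/I$ is factorial and satisfies $(S_k)$.
\item $\deg T/I\le(\delta+m)^3$.
\item The degrees of the minimal generators of $I$ are those of $M$, increased by $m$.
\end{enumerate}
\end{Proposition}

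\begin{proof}
Set $N=M\otimes_ST$ and $\psi=\sum_{i<j}z_{ij}\,m_i\wedge m_j$. We view $\psi$ also as an alternating map $N^*\to N$. The wedge product with the divided power $\psi^{(h)}$ defines a graded map $\pi\colon N\to T(m)$. Let $I(m)$ be its image. Omitting the twists, we consider
\begin{equation}\label{pf}
0\to T\xrightarrow{\pi^*}N^*\xrightarrow{\psi}N\xrightarrow{\pi}T\to T/I\to0.
\end{equation}

Let $\pp\in U$, and renumber so that $m_1,\dots,m_{2h+1}$ is a basis of $M_\pp$. In this basis the $(i,j)$ entry of $\psi$, for $i<j$, is $z_{ij}$ plus a linear combination of the variables $z_{i'j'}$ with $j'>2h+1$. So $\psi$ is a generic alternating matrix over $S_\pp$. Hence \eqref{pf} is exact over $S_\pp$, and
\begin{equation}\label{local}
S_\pp\otimes_ST/I\cong S_\pp\otimes_KE,
\end{equation}
where $E$ is a polynomial ring over the generic Pfaffian ring. Since the modules preceding $T/I$ are torsionfree, \eqref{pf} is a complex.

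At a prime of $T$ which does not lie over $U$, the ring $T$ has depth at least $k+3$, and $N$ and $N^*$ have depth at least $k+2$. By the acyclicity lemma of Peskine and Szpiro, \eqref{pf} is exact. It follows that $T/I$ has depth at least $k$ at these primes.

Thus all associated primes of $T/I$ lie over $U$ and have height three. Over $U$ the ring $T/I$ is normal and Cohen--Macaulay, by \eqref{local}. The remaining part of $\Spec T/I$ has codimension at least $k\ge2$. Therefore $T/I$ satisfies $(S_k)$ and is normal. Being graded, it is a domain.

Let $g\in S$ be a prime element. The associated primes of $g(T/I)$ have height one, so they lie over $U$. Since $(S_\pp/gS_\pp)\otimes_KE$ is a domain whenever $g\in\pp\in U$, we see from \eqref{local} that they all contract to $gS$. Applying \eqref{local} with $\pp=gS$, we conclude that $g$ is prime in $T/I$. After inverting all prime elements of $S$, the ring $T/I$ becomes the factorial ring $\mathrm Q(S)\otimes_KE$, where $\mathrm Q(S)$ is the fraction field of $S$. By Nagata's criterion $T/I$ is factorial. This proves (a).

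The forms $\pi(m_i)$ have degree $\delta+m$ and generate $I$ over $U$. So they generate an ideal of height three, and $I$ contains a regular sequence of three forms of degree $\delta+m$. This gives (b).

Finally, we grade $T$ also by the degree in the $z_{ij}$. In this grading $I$ is generated in degree $h\ge2$, so it is nondegenerate. The image of $\psi$ lies in $(z_{ij})N$. Hence $\pi$ maps a minimal system of generators of $M$ to a minimal system of generators of $I$, which is (c).
\end{proof}

\subsection{Koszul cycles with a generator of large degree}

Set $l=k+1$ and $b=2l$. Let $c\ge b$ and $d\ge2$ be integers, and set $a=c(d-1)+1$. We grade $K[x_0,\dots,x_c,y_0,\dots,y_b,u,v]$ by the degrees in the $x_i$, in the $y_i$, and in $u,v$. Let $\KK$ be the Koszul complex on the $c+b+3$ forms
\[
x_i^d-x_0^{d-1}x_{i+1}\ \ (1\le i<c),\quad x_c^d,\quad x_0^a,\quad y_0,\dots,y_b,\quad x_0u+x_1v.
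\]
Towers of binomials like these are a familiar source of large degrees, see for instance \cite[Section 4]{Cho}. We consider the complex
\[
G=\bigoplus_{t_1,\dots,t_l,s\in\ZZ}\KK_{(a+t_1,t_1,s)}\otimes_K\cdots\otimes_K\KK_{(a+t_l,t_l,s)},
\]
graded by $t_1+\dots+t_l+s$.

Let $R$ and $R'$ be the Segre rings of $\PP^c\times\PP^b$ and $(\PP^1)^l$, with Noether normalizations $A$ and $A'$. Then $G$ is a bounded complex of modules over $R^{\otimes l}\otimes_KR'$, and hence over the polynomial ring $S=A^{\otimes l}\otimes_KA'$. Let $\nn_1,\dots,\nn_l\subset S$ be the ideals generated by the variables of the $l$ copies of $A$. Let $U$ be the set of primes containing none of the $\nn_i$. Its complement has codimension $c+b+1\ge k+3$.

\begin{Proposition}\label{cycles}
Let $M=\Ker(G_l\to G_{l-1})$.
\begin{enumerate}[{\rm (a)}]
\item $M$ has a minimal generator of degree at least $d^c$.
\item For $\pp\in U$, the module $M_\pp$ is free and is the image of $(G_{l+1})_\pp$.
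\item $M$ is reflexive, and $M_\pp$ and $M_\pp^*$ have depth at least $k+2$ for $\pp\notin U$.
\end{enumerate}
\end{Proposition}

\begin{proof}
We first compute the homology of the strands of $\KK$.

\begin{Claim}\label{claim}
The complex $\KK_{(a+t,t,s)}$ is exact unless $t=0$ and $s\ge0$. For $t=0$ and $0\le s<d^c$ its homology is concentrated in degree $0$. For $t=0$ and $s\ge d^c$ its homology is nonzero and concentrated in degree $1$.
\end{Claim}

\begin{proof}[Proof of Claim \ref{claim}]
Let $B$ be the quotient of $K[x_0,\dots,x_c]$ by the first $c$ forms. Since $B/x_0B=K[x_1,\dots,x_c]/(x_1^d,\dots,x_c^d)$, the ring $B$ is a complete intersection. It is free over $K[x_0]$, with a basis in degrees at most $a-1$. Setting $x_0=1$ therefore identifies both $B_{a-1}$ and $B_a$ with $W=K[x_1]/(x_1^{d^c})$.

All the forms except the last one constitute a regular sequence, whose quotient ring $(B/x_0^aB)[u,v]$ has degree $0$ in the $y_i$. So the strand is exact for $t\ne0$. For $t=0$ it has the same homology as
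\[
W\otimes K[u,v]_{s-1}\xrightarrow{\ u+x_1v\ }(W/K\cdot1)\otimes K[u,v]_s.
\]
At every point $(u:v)\in\PP^1$ the map $u+x_1v\colon W\to W/K\cdot1$ is surjective. Indeed, $u+x_1v$ is a unit of $W$ if $u\ne0$, and it generates the maximal ideal if $u=0$. Hence we have an exact sequence
\[
0\to\Oc_{\PP^1}(-d^c)\to W\otimes\Oc_{\PP^1}(-1)\to(W/K\cdot1)\otimes\Oc_{\PP^1}\to0.
\]
For $s\ge0$ it shows that the first homology of the strand is $H^0(\Oc_{\PP^1}(s-d^c))$, and that the zeroth homology is $H^1(\Oc_{\PP^1}(s-d^c))$. The claim follows.
\end{proof}

All $l$ factors in a summand of $G$ have the same $s$. So the K\"unneth formula gives $H_j(G)=0$ for $j\ne0,l$. It also shows that $H_0(G)$ has finite length, that $H_l(G)$ is nonzero with initial degree $d^c$, and that both modules are annihilated by all $\nn_i$. Since $M$ maps onto $H_l(G)$, this proves (a). We also obtain an exact sequence
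\begin{equation}\label{res}
0\to M\to G_l\to\cdots\to G_0\to H_0(G)\to0.
\end{equation}

The module $G_j$ is a direct sum of $\binom{l(c+b+3)}{j}$ modules of the form
\begin{equation}\label{summand}
D(\Lc_1)\otimes_K\cdots\otimes_KD(\Lc_l)\otimes_KD(\Nc).
\end{equation}
Here each $\Lc_i$ is a line bundle on $\PP^c\times\PP^b$ whose two degrees have absolute value at most $2cd$, and $\Nc$ is a line bundle on $(\PP^1)^l$ whose degrees are $0$ or $-1$. No twist of $\Nc$ has intermediate cohomology, so $D(\Nc)$ is a free $A'$-module. Thus over $U$ the complex $G$ is a bounded exact complex of locally free modules, and (b) follows.

The twists of $\Lc_i$ can have intermediate cohomology only in degrees $b$ and $c$, and $c\ge b$. By Lemma \ref{segre} and local duality,
\[
\depth D(\Lc_i)\ge b+1\quad\text{and}\quad\Ext^j_A(D(\Lc_i),A)=0\ \text{ for }0<j<b.
\]
Hence each $\nn_i$ contains a $G_j$-regular sequence of length $b+1$. By \eqref{res} we get $\depth M_\pp\ge l+1=k+2$ for $\pp\notin U$. Together with (b), this implies that $M$ is reflexive.

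By the K\"unneth formula $\Ext^j_S(G_i,S)=0$ for $0<j<2l$ and all $i$. Moreover, $\Ext^j_S(H_0(G),S)=0$ for $j\le2l$, because $\dim S>2l$. Shifting dimensions along \eqref{res}, we find $\Ext^j_S(M,S)=0$ for $1\le j\le l-1$. The dual of a free resolution of $M$ now exhibits $M^*$ as an $(l+1)$st syzygy. This completes the proof of (c).
\end{proof}

\begin{Theorem}\label{factorial}
For every $k\ge2$ there is a constant $C$ with the following property. For all integers $c\ge2k+2$ and $d\ge2$ there is a nondegenerate graded prime ideal $I$ of height three, in a standard graded polynomial ring $T$ with at most $c^C$ variables, such that
\begin{enumerate}[{\rm (a)}]
\item $T/I$ is factorial and satisfies $(S_k)$;
\item $\deg T/I\le c^Cd^3$;
\item $I$ has a minimal generator of degree at least $d^c$.
\end{enumerate}
\end{Theorem}

\begin{proof}
We call a quantity {\it small} if it is bounded by a power of $c$ whose exponent depends only on $k$. The dimension of $S$ and the degree $\binom{c+b}{b}$ of $\PP^c\times\PP^b$ are small. So are the number of summands \eqref{summand} in $G_l$ and $G_{l+1}$, and the ranks of these two modules. The modules $D(\Nc)$ belong to a finite list depending only on $k$, and are generated in nonnegative degrees.

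Let $M$ be the module of Proposition \ref{cycles}. After adding at most five copies of $S$, we may assume that its rank $\rho=2h+1$ is odd and at least five. We apply Lemma \ref{segre}(b) to the factors $D(\Lc_i)$ in \eqref{summand}. For $G_l$, it shows that $M$ embeds into a direct sum of copies of $S(2lcd)$. For $G_{l+1}$, it shows that $M$ is generated over $U$ by a small number of homogeneous elements of degree at most $\delta_0$, where $\delta_0>0$ and $\delta_0/d$ is small. By Lemma \ref{chern},
\[
-\rho\delta_0\le c_1(M)\le2\rho lcd.
\]

Set $\delta=2\delta_0$. We multiply each of these elements by the appropriate power of each variable of $S$. This gives a small number $\mu$ of elements of degree $\delta$ which still generate $M$ over $U$. Now Proposition \ref{pfaffian} applies. The integer $m=h(2\delta+1)+c_1(M)$ satisfies
\[
m\ge2(\rho-1)\delta_0-\rho\delta_0\ge0,
\]
and $(\delta+m)/d$ is small. The ring $T$ has $\dim S+\binom\mu2$ variables. All assertions follow from Propositions \ref{pfaffian} and \ref{cycles}(a).
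\end{proof}

Take $d=2$ and let $c$ grow. Then $\deg T/I\le8c^C$, while $I$ needs a generator of degree at least $2^c$. Thus the degree of this generator is exponential in a power of $\deg T/I$. If the degrees $\deg T/I$ were bounded, so would be the regularities of the ideals $I$, by \cite{CCMPV}. Hence they are unbounded, and we obtain the second theorem of the introduction.

\begin{thebibliography}{99}

\bibitem{Av} L. L. Avramov, {\it A class of factorial domains}, Serdica 5 (1979).

\bibitem{B} N. Bourbaki, {\it Commutative Algebra, Chapters 1--7}, Springer, 1989.

\bibitem{BH} W. Bruns, J. Herzog, {\it Cohen--Macaulay Rings}, revised edition, Cambridge University Press, 1998.

\bibitem{BE} D. A. Buchsbaum, D. Eisenbud, {\it Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3}, Amer. J. Math. 99 (1977).

\bibitem{CCMPV} G. Caviglia, M. Chardin, J. McCullough, I. Peeva, M. Varbaro, {\it Regularity of prime ideals}, Math. Z. 291 (2019).

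\bibitem{Ch} M.-C. Chang, {\it Characterization of arithmetically Buchsbaum subschemes of codimension 2 in $\PP^n$}, J. Differential Geom. 31 (1990).

\bibitem{Cho} J. Choe, {\it Castelnuovo--Mumford regularity of unprojections and the Eisenbud--Goto regularity conjecture}, arXiv:2206.06151.

\bibitem{EG} D. Eisenbud, S. Goto, {\it Linear free resolutions and minimal multiplicity}, J. Algebra 88 (1984).

\bibitem{ES} D. Eisenbud, F.-O. Schreyer, {\it Betti numbers of graded modules and cohomology of vector bundles}, J. Amer. Math. Soc. 22 (2009).

\bibitem{EvG} E. G. Evans, P. Griffith, {\it Local cohomology modules for normal domains}, J. London Math. Soc. 19 (1979).

\bibitem{GP} L. Gruson, C. Peskine, {\it Section plane d'une courbe gauche: postulation}, in: Enumerative Geometry and Classical Algebraic Geometry, Progr. Math. 24, Birkh\"auser, 1982.

\bibitem{HKS} J. Herzog, S. Kumashiro, D. I. Stamate, {\it Graded Bourbaki ideals of graded modules}, arXiv:2002.09596.

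\bibitem{Kl} S. L. Kleiman, {\it The transversality of a general translate}, Compositio Math. 28 (1974).

\bibitem{KL} H. Kleppe, D. Laksov, {\it The algebraic structure and deformation of Pfaffian schemes}, J. Algebra 64 (1980).

\bibitem{La} O. A. Laudal, {\it A generalized trisecant lemma}, in: Algebraic Geometry (Troms\o, 1977), Lecture Notes in Math. 687, Springer, 1978.

\bibitem{MMM} P. Mantero, J. McCullough, L. E. Miller, {\it Singularities of Rees-like algebras}, arXiv:1903.00973.

\bibitem{Mc} J. McCullough, {\it A family of ideals with few generators in low degree and large projective dimension}, Proc. Amer. Math. Soc. 139 (2011).

\bibitem{MP} J. McCullough, I. Peeva, {\it Counterexamples to the Eisenbud--Goto regularity conjecture}, J. Amer. Math. Soc. 31 (2018).

\bibitem{Me} E. Mezzetti, {\it Differential-geometric methods for the lifting problem and linear systems on plane curves}, J. Algebraic Geom. 3 (1994).

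\bibitem{MR} E. Mezzetti, I. Raspanti, {\it A Laudal-type theorem for surfaces in $\PP^4$}, Rend. Sem. Mat. Univ. Politec. Torino 48 (1990).

\bibitem{Mi} M. Miller, {\it Bourbaki's theorem and prime ideals}, J. Algebra 64 (1980).

\bibitem{MPS} J. Moraga, J. Park, L. Song, {\it Regularity of structure sheaves of varieties with isolated singularities}, arXiv:1808.09713.

\bibitem{Ro} M. Roggero, {\it Lifting problem for codimension two subvarieties in $\PP^{n+2}$: border cases}, in: Geometric and Combinatorial Aspects of Commutative Algebra, Dekker, 2001.

\bibitem{SUV} A. Simis, B. Ulrich, W. V. Vasconcelos, {\it Rees algebras of modules}, Proc. London Math. Soc. 87 (2003).

\bibitem{U} B. Ullery, {\it Designer ideals with high Castelnuovo--Mumford regularity}, arXiv:1305.5966.

\bibitem{Va} M. Valenzano, {\it Bounds on the degree of codimension two integral varieties in projective space}, J. Pure Appl. Algebra 158 (2001).

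\bibitem{W} C. H. Walter, {\it Pfaffian subschemes}, J. Algebraic Geom. 5 (1996).

\end{thebibliography}

\end{document}
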